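\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bomg}{\boldsymbol{\omega}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rec}{rec}
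\DeclareMathOperator{\tr}{tr}

\title[Exceptional ordinary reductions]{Exceptional ordinary reductions of K3 surfaces and of abelian surfaces with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a K3 surface over a number field, without complex multiplication, whose geometric Picard lattice has rank $18$ and non-square discriminant, we prove that the Picard rank jumps at infinitely many primes of \emph{ordinary} reduction. We also prove that an abelian surface over a number field whose geometric endomorphism algebra is a real quadratic field is isogenous to the square of an ordinary elliptic curve modulo infinitely many primes, and that infinitely many CM fields arise in this way.

Both results follow from a theorem on GSpin Shimura surfaces. Its proof replaces the Arakelov height by an $\ell$-adic reciprocity law to which supersingular primes do not contribute. No assumption is made on the number field or on the places of bad reduction.
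\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Picard rank jumps at ordinary primes}
Let $X$ be a K3 surface over a number field $K$. Shankar, Shankar, Tang and Tayou \cite{SSTT} proved that the geometric Picard rank of $X$ jumps modulo infinitely many primes when $X$ has potentially good reduction everywhere, and Tayou \cite{Tay} removed this hypothesis. These proofs say nothing about the Newton polygons at the primes they produce. Since the rank jumps at every supersingular prime, they leave open the possibility that there are no other jumps at all. This is the source of the alternative in \cite[Corollary 1.3]{SSTT}.

One expects on the contrary that, in the absence of complex multiplication, infinitely many jumps occur at ordinary primes. We prove this in the following case.

\begin{theorem}\label{k3}
Let $X$ be a K3 surface over a number field $K$, without complex multiplication. Assume that $\Pic(X_{\overline K})$ has rank $18$ and that the absolute value of its discriminant is not a square. Then there are infinitely many finite places of $K$ at which the reduction of $X$ is ordinary and has geometric Picard rank $20$.
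\end{theorem}

After a finite extension of $K$, these places have density zero by \cite[Theorem 1]{Ch14}.

\subsection{Ordinary splitting of abelian surfaces}
Following the work of Charles \cite{Ch18} on pairs of elliptic curves, Shankar and Tang \cite{ST} proved that an abelian surface with real multiplication has infinitely many geometrically non-simple reductions. Here too, the reductions obtained might all be supersingular. We show that they are not.

\begin{theorem}\label{surf}
Let $S$ be an abelian surface over a number field $K$ such that $\End(S_{\overline K})\otimes\Q$ is a real quadratic field. Then there are infinitely many finite places of $K$ at which the reduction of $S$ is geometrically isogenous to the square of an ordinary elliptic curve. Moreover, infinitely many imaginary quadratic fields occur as the endomorphism algebras of these elliptic curves.
\end{theorem}

Complex multiplication has to be excluded. Indeed, a geometrically simple CM surface is isogenous to the canonical lift of each of its ordinary reductions, so these are all simple.

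For a weight two newform with quadratic coefficient field, Murty \cite[Conjecture 3.4]{Mur} has made a prediction of Lang--Trotter type for the primes at which the Hecke eigenvalue is rational; see also \cite{VH}. In this direction we obtain the following.

\begin{corollary}\label{newform}
Let $\sum a_nq^n$ be a newform of weight $2$ and trivial character with quadratic coefficient field, without complex multiplication or inner twists. Then $a_p^2$ is a non-zero rational integer for infinitely many primes $p$.
\end{corollary}

\subsection{GSpin Shimura surfaces}
Let $(V,Q)$ be a quadratic space over $\Q$ of signature $(2,2)$ whose discriminant is not a square. Its even Clifford algebra $B$ is a quaternion algebra over a real quadratic field $F$. The associated GSpin Shimura variety $M$ is a Hilbert modular surface if $B$ is split and a compact quaternionic surface otherwise. A point $x$ of $M$ determines an abelian fourfold $A_x$ with multiplication by $B$.

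We say that a point over a finite field is \emph{exceptional} if, after a finite extension, its Frobenius endomorphism $\pi$ satisfies $\pi+\overline\pi\in\Z$. If such a point is not supersingular, then $\Q(\pi)$ is an imaginary quadratic field, which we call its \emph{Frobenius field}. Our main theorem is the following.

\begin{theorem}\label{main}
Let $K$ be a number field and let $x\in M(K)$ satisfy $\End(A_{x,\overline K})\otimes\Q=B$. Then infinitely many imaginary quadratic fields occur as Frobenius fields of exceptional, non-supersingular reductions of $x$. In particular, $x$ has infinitely many reductions which are both exceptional and ordinary.
\end{theorem}

We do not settle the question of \S1.1 for all K3 surfaces. When the discriminant is a square, the main term of our reciprocity law vanishes. In signature $(b,2)$ with $b\geq3$, we know of no substitute for the character on which the law is based.

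\subsection{Strategy of the proof}
Suppose that only finitely many Frobenius fields occur. As in \cite{ST}, we evaluate a Borcherds product $\Psi$ with compact divisor on the Hecke translates of $x$ at a split prime of $F$. Unlike \cite{ST}, we fix this prime, lying above $\ell$, and let the level tend to infinity.

\begin{enumerate}
\item Using results of Bruinier \cite{Bru} and Howard--Madapusi Pera \cite{HM}, we choose $\Psi$ of non-zero weight so that its divisor contains no closed point having one of the given Frobenius fields, see Proposition \ref{borcherds}.
\item A Hecke translate corresponds to a cyclic subgroup, and hence carries a Galois character: the ratio of the two eigenvalues of the corresponding Borel subgroup. We pair the logarithm of this character with the value of $\Psi$ by class field theory. At a supersingular prime the ratio is a root of unity, so such a prime contributes nothing, whatever the intersection multiplicity. Thus only the places above $\ell$ contribute, see Proposition \ref{away}.
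\item We compute the contribution of a place above $\ell$ using Serre--Tate coordinates and Coleman's norm operator \cite{Col}. It is the $\ell$-adic logarithm of an algebraic number $\xi_v$, up to a non-zero factor, plus an oscillating term of mean zero. This is the main step, see Proposition \ref{local}.
\item We choose $\ell$ so that the numbers $\log\xi_v$ do not cancel, see Proposition \ref{choice}. This is where we use that $F$ is a field, and it contradicts the reciprocity law. One degenerate case is treated separately in Proposition \ref{conjugate}.
\end{enumerate}

The idea of producing new primes from a reciprocity law is due to Elkies \cite{Elk}. On modular curves, our character is essentially that of the Shimura covering \cite{Maz}, and our sum of local symbols is an $\ell$-adic height in the spirit of Mazur and Tate \cite{MT}. No archimedean or diophantine estimate is needed.

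\subsection{Organization of the paper}
In \S\ref{gspin} we recall the properties of $M$ that we need and construct $\Psi$. In \S\ref{law} we state the reciprocity law and treat the places not above $\ell$. The places above $\ell$ are treated in \S\ref{atl}, and $\ell$ is chosen in \S\ref{sec_choice}. We prove Theorem \ref{main} in \S\ref{proof} and deduce the applications in \S\ref{app}.

\subsection{Notations}
\begin{enumerate}
\item $\Gal_k$ is the absolute Galois group of a field $k$, and $a\mapsto a'$ is the non-trivial automorphism of $F$.
\item $\chi$ is the $\ell$-adic cyclotomic character. The local reciprocity map $\rec$ sends uniformizers to arithmetic Frobenius elements.
\item $W=W(\overline\bF_\ell)$, with Frobenius $\sigma$, and $W\langle y\rangle$ is the ring of power series over $W$ whose coefficients tend to zero.
\item $\val$ and $\log$ are the $\ell$-adic valuation and logarithm, with $\val\ell=1$ and $\log\ell=0$.
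\end{enumerate}

\section{The GSpin Shimura surfaces and their special divisors}\label{gspin}

\subsection{Integral models}\label{models}
Fix a maximal lattice $L\subset V$, and let $M$ be the corresponding Shimura variety for
\[G=\GSpin(V)=\{g\in B^\times:\mathrm{Nrd}(g)\in\mathbb G_m\}.\]
Let $\cM$ be its normal flat model over $\Z$ and $\bomg$ the line bundle of weight one modular forms. We write $A$ for the even part of the Kuga--Satake abelian scheme. For a point over a field $k$ and a prime $t$ invertible in $k$, the group $\Gal_k$ acts on the $t$-adic Tate module of $A$ through $G(\Q_t)$, and hence acts on $V_t=V\otimes\Q_t$. We use the following standard facts, see \cite[\S4]{AGHM}, \cite[\S6]{HM} and \cite[\S2]{SSTT}.

\begin{enumerate}
\item Over each $\Z_{(p)}$, the stack $\cM$ is finite over a Siegel moduli stack, by means of an abelian scheme isogenous to a power of $A$. So a point over a discretely valued field is potentially integral if and only if $A$ has potentially good reduction there.
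\item For $m\in\Z_{>0}$, the special divisor $\cZ(m)\to\cM$ is finite. A $k$-point of $\cZ(m)$ determines a $\Gal_k$-invariant vector $\lambda\in V_t$ with $Q(\lambda)=m$.
\item The Hecke correspondences at $\ell$ extend to finite \'etale correspondences on $\cM[1/\ell]$. The bundle $\bomg$ is equivariant for them, and so is $A$ up to quasi-isogeny.
\end{enumerate}

The group $G$ is the full group of $B$-linear symplectic similitudes of $H_1(A,\Q)\cong B$, so $M$ is a PEL Shimura variety of type C. By spreading out, there is an integer $N$, divisible by $30\det(L)$ and by the primes ramified in $F$ or $B$, with the following property.

\begin{enumerate}\setcounter{enumi}{3}
\item $\cM[1/N]$ is the PEL moduli stack of \cite[\S5]{Kot}, and on it $\bomg^2\cong\det\mathrm{Lie}(A)^\vee$, compatibly with the Hecke operators of the derived group of $G$.
\end{enumerate}

If $\ell\nmid N$ splits in $F$, then $A[\ell^\infty]=G_1^2\times G_2^2$, where the $\ell$-divisible groups $G_i$ have dimension $1$ and height $2$ and correspond to the two primes of $F$ above $\ell$. By the Serre--Tate theorem, deforming a point of $\cM(\overline\bF_\ell)$ amounts to deforming $G_1$ and $G_2$.

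\subsection{Exceptional points}
For a point over $\bF_q$, the Frobenius endomorphism of $A$ satisfies $\pi^2-a\pi+q=0$ with $a\in\mathcal O_F$. Let $\alpha,\overline\alpha$ be the roots of $X^2-aX+q$, and let $\beta,\overline\beta$ be those of $X^2-a'X+q$. The eigenvalues of Frobenius on $V_t$ are
\[\alpha\beta/q,\qquad\alpha\overline\beta/q,\qquad\overline\alpha\beta/q,\qquad\overline\alpha\overline\beta/q.\]
The point is exceptional if and only if one of them is a root of unity, and supersingular if and only if $\alpha/\overline\alpha$ is one. These numbers have degree at most $4$, so any such root of unity has order dividing $120$.

\begin{lemma}\label{ordinary}
An exceptional point of characteristic $p\nmid N$ is ordinary or supersingular.
\end{lemma}
\begin{proof}
We may assume that $a\in\Z$. As $B$ is split above $p$, the group $A[p^\infty]$ is isogenous to the square of a $p$-divisible group of height $4$, with slopes $s,s,1-s,1-s$. If $s\neq1/2$, then $2s$ is an integer, so $s\in\{0,1\}$.
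\end{proof}

\subsection{A Borcherds product}
Let $\mathcal S$ be an infinite set of positive integers represented by $L$, with bounded valuation at every prime dividing $2\det(L)$. By \cite[Theorem 1.1, Proposition 3.1]{Bru}, there is a weakly holomorphic form for $L$ with integral coefficients and non-zero constant term whose principal part is supported on $\mathcal S$. By \cite[Theorem A]{HM}, a power of its Borcherds product is a rational section of $\bomg^w$ on $\cM$, with $w\neq0$, whose divisor on $\cM$ is a finite linear combination of the $\cZ(m)$ with $m\in\mathcal S$.

\begin{proposition}\label{borcherds}
Let $\cK$ be a finite set of imaginary quadratic fields. There are $w\neq0$ and a rational section $\Psi$ of $\bomg^w$ on $\cM$ such that the support $\cD$ of its divisor has the following properties.
\begin{enumerate}
\item $\cD$ is proper over $\Z$.
\item Every closed point of $\cD$ is exceptional, and it is either supersingular or has Frobenius field outside $\cK$.
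\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $\cK\neq\emptyset$. For each $k\in\cK$, choose two primes not dividing $N$ which are inert in $F$ and split in $k$, and let $\mathcal T$ be the set of all these primes. For $t\in\mathcal T$, the lattice $L\otimes\Z_t$ is the sum of a hyperbolic plane and the norm form of the unramified quadratic extension. So there is $\lambda_0\in L$ such that $Q(\lambda_0)$ is positive and exactly divisible by each $t\in\mathcal T$. We take
\[\mathcal S=\Bigl\{Q(\lambda_0)d^2: d\text{ prime to }N\textstyle\prod_{t\in\mathcal T}t\Bigr\}\]
and let $\Psi$ be the section described above. If $t\in\mathcal T$, $\lambda\in V_t$ and $Q(\lambda)\in\mathcal S$, then $\lambda^\perp$ is anisotropic. Otherwise, by Witt cancellation, the unramified norm form would represent $Q(\lambda)$, which has odd valuation.

Let $m\in\mathcal S$ and consider a point of $\cZ(m)$ over a complete discretely valued field. Choose $t\in\mathcal T$ different from the residue characteristic. An open subgroup of inertia acts by unipotent elements of $\GSpin(\lambda^\perp)(\Q_t)$, and these are trivial because $\lambda^\perp$ is anisotropic. So $A$ has potentially good reduction, and $\cZ(m)$ is proper. This proves (1).

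At a point of $\cZ(m)$ over a finite field, Frobenius fixes $\lambda$, so the point is exceptional. Suppose that it is not supersingular and has Frobenius field $k\in\cK$. Choose $t\in\mathcal T$ split in $k$ and different from the characteristic. After a finite extension, Frobenius has the eigenvalue $\alpha/\overline\alpha\in\Q_t\setminus\{\pm1\}$ on $V_t$. An eigenvector is isotropic and orthogonal to $\lambda$, which is a contradiction.
\end{proof}

\section{The reciprocity law}\label{law}

Let $x\in M(K)$ be as in Theorem \ref{main}, and write $A=A_x$ from now on. Let $\Psi$ be as in Proposition \ref{borcherds}, and let $\ell\nmid N$ be split in $F$. Replacing $\Psi$ by a power, we assume that $\ell-1$ divides $w$.

\subsection{Hecke translates and local symbols}
Let $T$ be the Tate module of $G_1$. It is free of rank $2$ over $\Z_\ell$, and $\Gal_K$ acts on it with determinant $\chi$. For $n\geq0$, let $\Lambda_n$ be the set of lattices of the form $T'=\langle\ell^nf_1,\ell^{-n}f_2\rangle$, where $f_1,f_2$ is a basis of $T$.

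The element $(\mathrm{diag}(\ell^n,\ell^{-n}),1)$ of $\mathrm{SL}_2(\Q_\ell)^2\subset G(\Q_\ell)$ defines a Hecke correspondence $p_1,p_2:\cY_n\to\cM[1/\ell]$, and the fiber of $p_1$ above $x$ is the $\Gal_K$-set $\Lambda_n$. So each $T'\in\Lambda_n$ gives a point $x_{T'}$ of $M$ and a quasi-isogeny $\varphi:A\to A_{x_{T'}}$. Since $\End(A_{\overline K})\otimes\Q=B$, none of these points lies on a special divisor. We set
\[\varepsilon(T')=\varphi^*\Psi(x_{T'})/\Psi(x)\in K(T')^\times,\]
where $K(T')$ is the fixed field of the stabilizer of $T'$. This is a value of the rational function $p_2^*\Psi/p_1^*\Psi$ on $\cY_n$.

The group $\ell^{-n}T'/T$ is cyclic of order $\ell^{2n}$, and $\Gal_{K(T')}$ acts on it by a character $\chi_{T'}$. We define
\[\psi_{T'}=\log\bigl(\chi_{T'}^2\,\chi^{-1}\bigr):\Gal_{K(T')}\longrightarrow\Z/\ell^n\Z.\]
For a place $v$ of $K$, fix $\overline K\subset\overline{K_v}$ and put
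\[I_v(n)=\sum_{T'\in\Gal_{K_v}\backslash\Lambda_n}\psi_{T'}\bigl(\rec_{K_v(T')}\varepsilon(T')\bigr)\in\Z/\ell^n\Z.\]
The $\Gal_{K_v}$-orbits in the $\Gal_K$-orbit of $T'$ correspond to the places of $K(T')$ above $v$. Artin reciprocity for the fields $K(T')$ therefore gives
\begin{equation}\label{reciprocity}
\sum_vI_v(n)=0\qquad(n\geq1).
\end{equation}

\subsection{The places not above $\ell$}

\begin{proposition}\label{away}
Assume that $A$ is semistable and that $\cK$ contains the Frobenius field of every exceptional, non-supersingular reduction of $x$. Then $I_v(n)=0$ for all $v\nmid\ell$.
\end{proposition}
\begin{proof}
Archimedean places contribute nothing because $\ell$ is odd. Let $v$ be finite, above $p\neq\ell$. An inertia element $g$ satisfies $(g-1)^2=0$ on $T$. If it fixes $T'$, then $(\chi_{T'}(g)-1)^2\equiv0\pmod{\ell^{2n}}$, so $\psi_{T'}(g)=0$. Thus $\psi_{T'}$ is unramified, and its term in $I_v(n)$ is $\psi_{T'}(\mathrm{Frob})$ times the valuation of $\varepsilon(T')$. There are three cases.

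If the reduction is good and supersingular, then $\mathrm{Frob}^{120}$ is a scalar on $T$. Hence $120\,\psi_{T'}(\mathrm{Frob})=0$, and $\psi_{T'}(\mathrm{Frob})=0$ since $\ell>5$.

If the reduction is good and not supersingular, then the reductions of $x$ and $x_{T'}$ are either not exceptional or have Frobenius field in $\cK$. They do not lie on $\cD$, so $\varepsilon(T')$ is a unit.

Suppose that the reduction is bad. Add a neat level structure prime to $p$ to $\cY_n$, and let $\cY_n^*$ be the minimal compactification over $\Z_{(p)}$ \cite[\S5.2]{MP}. It is normal and projective. As $V$ contains no isotropic plane, its boundary is finite over $\Z_{(p)}$ and so has codimension $2$. The divisor of $p_2^*\Psi/p_1^*\Psi$ on $\cY_n$ has proper support by Proposition \ref{borcherds}(1). So it is also the divisor of this function on $\cY_n^*$, and it does not meet the boundary. By normality, the function is a unit near the boundary. Our point specializes to the boundary, so $\varepsilon(T')$ is again a unit.
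\end{proof}

\section{The contribution from a place above $\ell$}\label{atl}

In this section $v$ is a place with $K_v=\Q_\ell$ at which $x$ has good reduction $\overline x$. We assume that $\overline x$ is ordinary and not exceptional.

\subsection{Partial Frobenius and Serre--Tate expansions}\label{ST}
Over $\bF_\ell$ we have $G_i=G_i^0\times G_i^{\mathrm{et}}$. The algebra of $B$-linear quasi-endomorphisms of $A_{\overline x}$ acts on $G_i^0$ and $G_i^{\mathrm{et}}$ by characters $c_i$ and $e_i$, which embed its tensor product with $\Q_\ell$ in $\Q_\ell^4$. So this algebra is the quartic CM field $F(\pi)$, and $c_1,e_1,c_2,e_2$ are its four embeddings in $\Q_\ell$. We have $\val c_i(\pi)=1$ and $\val e_i(\pi)=0$.

For $s\in\Z$, there is a point $\overline x_s\in\cM(\bF_\ell)$ with a quasi-isogeny $A_{\overline x}\to A_{\overline x_s}$ which preserves the PEL structure, is $\ell^s$ times an isomorphism on $G_1^0$, is $\ell^{-s}$ times an isomorphism on $G_1^{\mathrm{et}}$, and is an isomorphism on $G_2$ and away from $\ell$. This defines an action of $\Z$ on the finite set of ordinary points over $\bF_\ell$. Fix $r\geq1$ and an isomorphism $\overline x_r\cong\overline x$. The quasi-isogeny for $s=r$ becomes an element $\gamma\in F(\pi)^\times$ with
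\begin{equation}\label{gamma}
\val c_1(\gamma)=r,\qquad\val e_1(\gamma)=-r,\qquad\val c_2(\gamma)=\val e_2(\gamma)=0.
\end{equation}
We define the algebraic number
\begin{equation}\label{xi}
\xi_v=e_1(\pi)^{2r}c_1(\gamma)c_2(\gamma)\in\Q_\ell^\times.
\end{equation}
The goal of this section is the following result.

\begin{proposition}\label{local}
There are $\mu,\nu\in\Z_\ell^\times$ and $P^+,P^-\in W\langle y\rangle$ such that, for all $j\geq1$,
\[-\sum_{n=rj+1}^{rj+r}I_v(n)\equiv\frac{w\log\xi_v}{1-\ell}+P^+(\mu^{j+1})-P^+(\mu^j)-P^-(\nu^{j+1})+P^-(\nu^j)\pmod{\ell^{r(j-1)}}.\]
\end{proposition}

Choose trivializations $G_i\cong\mu_{\ell^\infty}\times\Q_\ell/\Z_\ell$ over $\overline\bF_\ell$ at $\overline x$, and transport them to each $\overline x_s$ by the isomorphisms just mentioned. They identify the deformation ring of $\overline x_s$ with $W[[X-1,Y-1]]$, where $X$ and $Y$ are the Serre--Tate parameters of $G_1$ and $G_2$, see \cite{Kat}. They also give an invariant differential $\omega_i$ on $G_i$, coming from the standard one on $\mu_{\ell^\infty}$. By \S\ref{models}(4), we may write
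\[\Psi=g_s(X,Y)\,(\omega_1\otimes\omega_2)^w\]
at $\overline x_s$. The series $g_s$ is a unit, because $\overline x_s$ is not exceptional. Let $q_1,q_2\in1+\ell W$ be the parameters of $x$.

Coleman's norm operator \cite{Col} is defined by $(\cN h)(X^\ell)=\prod_{\zeta^\ell=1}h(\zeta X)$. We always apply it in the variable $X$. It is multiplicative and commutes with $X\mapsto X^u$ for $u\in\Z_\ell^\times$. For units $h,\tilde h\in W[[X-1]]$ and $b\geq0$, it satisfies
\begin{equation}\label{coleman}
\cN h\equiv h^\sigma\pmod\ell,\qquad h\equiv\tilde h\pmod\ell\ \Longrightarrow\ \cN^bh\equiv\cN^b\tilde h\pmod{\ell^{b+1}}.
\end{equation}

\begin{lemma}\label{period}
Put $\kappa=\ell^{-r}c_1(\gamma)c_2(\gamma)$ and $h_s(X)=g_s(X,1)$. There are $\mu_0,\mu,\nu\in\Z_\ell^\times$ such that, for all $s\in\Z$,
\begin{enumerate}
\item $g_{s+r}(X,Y)=\kappa^wg_s(X^{\mu_0},Y^\mu)$;
\item $(\cN^{2r}h_{s-r})(X)\equiv h_s(X^\nu)\pmod\ell$.
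\end{enumerate}
\end{lemma}
\begin{proof}
A change of trivializations raises $X$ and $Y$ to unit powers. If it multiplies the map $\mu_{\ell^\infty}\to G_i^0$ by $u_i\in\Z_\ell^\times$, then it divides $\omega_i$ by $u_i$, and so multiplies the expansion of $\Psi$ by $(u_1u_2)^w$. Under $\overline x_{s+r}\cong\overline x_s$, the two trivializations differ by the unit parts of the $c_i(\gamma)$ and $e_i(\gamma)$. This gives (1).

Since $\Psi$ is defined over $\Z_\ell$ and $\overline x_s$ over $\bF_\ell$, the series $g_s^\sigma$ is the expansion of $\Psi$ at $\overline x_s$ for the $\sigma$-conjugate trivializations. These differ from the given ones by units independent of $s$, as the quasi-isogenies are defined over $\bF_\ell$. Together with (1), this gives $h_{s-r}^{\sigma^{2r}}(X)=u^wh_s(X^\nu)$ with $u,\nu\in\Z_\ell^\times$ independent of $s$. Now (2) follows from \eqref{coleman} and $u^w\equiv1\pmod\ell$.
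\end{proof}

\subsection{The local symbols}
Let $T^0\subset T$ be the Tate module of the connected part. The group $\Gal_{\Q_\ell}$ acts on $T/T^0$ by the unramified character $\eta$ with $\eta(\mathrm{Frob})=e_1(\pi)$, and on $T^0$ by $\chi\eta^{-1}$. Put $\theta=\chi\eta^{-2}$. By local class field theory, for $z\in\Q_\ell^\times$,
\[\log\theta(\rec z)=-\cL(z),\qquad\text{where }\cL(z)=\log z+2\val(z)\log e_1(\pi).\]

We say that a lattice $T'$ has \emph{slope} $s$ if $T'\cap\Q_\ell T^0=\ell^{-s}T^0$. For $|s|\leq n$, let $\Lambda(n,s)$ be the set of lattices of slope $s$ in $\Lambda_0\cup\dots\cup\Lambda_n$. Throughout, we write
\[a=n+s,\qquad b=n-s.\]
The map $T'\mapsto C=\ell^{-n}T'/T$ identifies $\Lambda(n,s)$ with the set of subgroups of $G_1(\overline\Q_\ell)$ which meet $G_1^0$ in a group of order $\ell^a$ and have image of order $\ell^b$ in $G_1^{\mathrm{et}}$. This set is $\Gal_{\Q_\ell}$-stable, so we may define
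\[\cE(n,s)=\cL\Bigl(\prod_{T'\in\Lambda(n,s)}\varepsilon(T')\Bigr),\qquad R(n)=\sum_{s=0}^n\cE(n,s)-\sum_{s=-n}^{-1}\cE(n,s).\]
We set $\cE(n,s)=0$ if $|s|>n$.

\begin{lemma}\label{symbols}
For $n\geq1$ and $|s|\leq n$, we have:
\begin{enumerate}
\item $-I_v(n)\equiv R(n)-R(n-1)\pmod{\ell^n}$;
\item $\cE(n,s)\equiv\cE(n-1,s)\pmod{\ell^{n-|s|}}$;
\item $\cE(n,s)=\ell^b\bigl(2ws\log e_1(\pi)-\log g_0(q_1,q_2)\bigr)+\log(\cN^bg_s)(q_1^{\ell^a},q_2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T'\in\Lambda_n$ have slope $s$. Looking at the subgroup $C\cap G_1^0$ of the cyclic group $C$ and at the quotient, we see that
\[\chi_{T'}\equiv\chi\eta^{-1}\pmod{\ell^a},\qquad\chi_{T'}\equiv\eta\pmod{\ell^b}\]
on the stabilizer of $T'$ in $\Gal_{\Q_\ell}$. So $\psi_{T'}$ is the restriction of $\log\theta$ if $s\geq0$, and of $-\log\theta$ if $s<0$. Moreover, $\theta\equiv1\pmod{\ell^{n-|s|}}$ on this stabilizer. By norm functoriality of $\rec$, the sum of $\log\theta(\rec\varepsilon(T'))$ over the orbits of slope $s$ in $\Lambda_n$ is $\cE(n-1,s)-\cE(n,s)$. This gives (1) and (2).

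The quotient of $G_1$ by $G_1^0[\ell^a]$ has parameter $q_1^{\ell^a}$. The subgroups of this quotient which lift the \'etale group of order $\ell^b$ correspond bijectively to the $\ell^b$-th roots $q'$ of $q_1^{\ell^a}$, and the further quotient has parameter $q'$. So for $T'\in\Lambda(n,s)$, the point $x_{T'}$ is the deformation of $\overline x_s$ with parameters $(q',q_2)$. We have $\varphi^*\omega_1=\ell^s\omega_1$ and $\varphi^*\omega_2=\omega_2$, whence
\[\varepsilon(T')=\ell^{ws}g_s(q',q_2)/g_0(q_1,q_2).\]
Taking the product over $q'$ gives (3).
\end{proof}

\subsection{Proof of Proposition \ref{local}}
We shall use the following remark. Put $\partial=X\frac{d}{dX}$. For a unit $h\in W[[X-1]]$ and $q\in1+\ell W$, Taylor's formula gives
\begin{equation}\label{taylor}
\log\frac{h(q^y)}{h(1)}=\sum_{i\geq1}\partial^{i-1}\Bigl(\frac{\partial h}h\Bigr)(1)\,\frac{(\log q)^i}{i!}\,y^i\in W\langle y\rangle.
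\end{equation}

Let $n=rj$. By Lemma \ref{symbols}(1), we have to compute $R(n+r)-R(n)$ modulo $\ell^{n-r}$. By Lemma \ref{symbols}(2), the terms $\cE(n+r,s)$ of $R(n+r)$ with $-r\leq s\leq-1$ may be replaced by $\cE(n,s)$. After regrouping, we get
\[R(n+r)-R(n)\equiv\Sigma^+-\Sigma^-\pmod{\ell^{n-r}},\]
where
\[\Sigma^+=\sum_{s=-r}^n\bigl(\cE(n+r,s+r)-\cE(n,s)\bigr),\qquad\Sigma^-=\sum_{s=-n}^{-1}\bigl(\cE(n+r,s-r)-\cE(n,s)\bigr).\]

\subsubsection{The sum $\Sigma^+$}
The two terms of each difference have the same index $b=n-s$, which runs from $0$ to $n+r$. As $a\geq n-r$, we may replace $q_1^{\ell^a}$ by $1$ in Lemma \ref{symbols}(3). By Lemma \ref{period}(1),
\[(\cN^bg_{s+r})(1,Y)=\kappa^{w\ell^b}(\cN^bg_s)(1,Y^\mu).\]
Since $s=rj-b$, it also follows that $(\cN^bg_s)(1,Y)$ is a constant multiple of $(\cN^bg_{-b})(1,Y^{\mu^j})$. Set
\[P_b^+(y)=\log\frac{(\cN^bg_{-b})(1,q_2^y)}{(\cN^bg_{-b})(1,1)}.\]
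As $2r\log e_1(\pi)+\log\kappa=\log\xi_v$, we obtain
\[\cE(n+r,s+r)-\cE(n,s)\equiv\ell^bw\log\xi_v+P_b^+(\mu^{j+1})-P_b^+(\mu^j)\pmod{\ell^{n-r}}.\]

The logarithmic derivative in $Y$ of $(\cN^bg_{-b})(1,Y)$ has the form $\sum_{\zeta^{\ell^b}=1}f(\zeta,Y)$ with $f\in W[[X-1,Y-1]]$. Such a sum is divisible by $\ell^b$: this is clear for monomials, and follows in general by continuity. So $P_b^+\in\ell^bW\langle y\rangle$ by \eqref{taylor}. With $P^+=\sum_{b\geq0}P_b^+$, we conclude that
\[\Sigma^+\equiv\frac{w\log\xi_v}{1-\ell}+P^+(\mu^{j+1})-P^+(\mu^j)\pmod{\ell^{n-r}}.\]

\subsubsection{The sum $\Sigma^-$}
Now the two terms of each difference have the same index $a=n+s$, which runs from $0$ to $n-1$, while $b>n$. Since $g_s(X,q_2)\equiv h_s(X)\pmod\ell$, Lemma \ref{symbols}(3) and \eqref{coleman} give
\[\cE(n,s)\equiv\log(\cN^bh_s)(q_1^{\ell^a})\pmod{\ell^n}.\]
Fix $a$, and for $ri>a$ put
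\[H_{a,i}(X)=(\cN^{2ri-a}h_{a-ri})(X^{\nu^{-i}}).\]
Applying $\cN^{2ri-a}$ to Lemma \ref{period}(2), we get $H_{a,i+1}\equiv H_{a,i}\pmod{\ell^{2ri-a+1}}$. So the $H_{a,i}$ converge to a unit $H_a$, and $H_a\equiv H_{a,i}\pmod{\ell^{ri}}$. By \eqref{taylor},
\[P_a^-(y)=\log\bigl(H_a(q_1^{\ell^ay})/H_a(1)\bigr)\]
lies in $\ell^aW\langle y\rangle$, and we have
\[\cE(n+r,s-r)-\cE(n,s)\equiv P_a^-(\nu^{j+1})-P_a^-(\nu^j)\pmod{\ell^n}.\]
With $P^-=\sum_{a\geq0}P_a^-$, this gives $\Sigma^-\equiv P^-(\nu^{j+1})-P^-(\nu^j)\pmod{\ell^n}$, and the proposition follows. \qed

\section{The choice of $\ell$}\label{sec_choice}

In this section we assume that $K$ is Galois over $\Q$ and contains $F$, and that all homomorphisms between the conjugates $A^\tau$, $\tau\in\Gal(K/\Q)$, are defined over $K$. Let $J$ be the set of $\tau$ such that $A^\tau$ is isogenous to $A$. Such an isogeny induces an automorphism of the center $F$ of the endomorphism algebra, so it is either $F$-linear or $F$-antilinear.

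\subsection{Galois representations}\label{galois}
Fix a prime $t\nmid N$ split in $F$. The rational $t$-adic Tate module of $A^\tau$ is $U_{\tau,1}^2\oplus U_{\tau,2}^2$, where each $U_{\tau,i}$ has dimension $2$ and cyclotomic determinant. We write $U_i$ for $U_{1,i}$. Let $\mathfrak g$ be the Lie algebra of the image of $\Gal_K$ acting on $\bigoplus U_{\tau,i}$.

By Faltings' theorem \cite{Fal}, $\mathfrak g$ is reductive, each $U_{\tau,i}$ is an absolutely irreducible $\mathfrak g$-module, and $U_{\tau,1}\not\cong U_{\tau,2}$. Since $A$ is isotypic, we also have $U_{\tau,i}\not\cong U_1$ for $\tau\notin J$. The semisimple algebra $[\mathfrak g,\mathfrak g]$ surjects onto each $\mathfrak{sl}(U_{\tau,i})$. Two of these surjections with the same kernel come from isomorphic $\mathfrak g$-modules, because the determinants agree. Hence $[\mathfrak g,\mathfrak g]$ is a product of copies of $\mathfrak{sl}_2(\Q_t)$, one for each isomorphism class of the $U_{\tau,i}$.

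\subsection{Non-vanishing of the main term}

\begin{proposition}\label{choice}
Assume that the isogenies $A^\tau\to A$ are $F$-linear for all $\tau\in J$. Then there is a prime $\ell\nmid N$, totally split in $K$, such that:
\begin{enumerate}
\item at every $v\mid\ell$, the reduction of $x$ is good, ordinary and not exceptional;
\item if the $\xi_v$ are defined using the same $r$ for all $v\mid\ell$, then $\sum_{v\mid\ell}\log\xi_v\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the elements $h\in\Gal_K$ with the following properties.
\begin{enumerate}
\item[(a)] The characteristic polynomial of $h$ is irreducible over $\Q_t$ on $U_{\tau,1}$ for $\tau\in J$. On every other $U_{\tau,i}$, it has distinct roots in $\Q_t$.
\item[(b)] On each $U_{\tau,1}\otimes U_{\tau,2}(-1)$, the element $h^{120}$ has no non-zero fixed vector, and the trace of $h$ is not in $\{-4,\dots,4\}$.
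\end{enumerate}
They form an open set. By \S\ref{galois}, it contains the exponential of a suitable small element of $[\mathfrak g,\mathfrak g]$, so it is non-empty. By Chebotarev's theorem, it contains a Frobenius element at a place $v_0$ of degree one, above an arbitrarily large prime $\ell$. This prime is totally split in $K$. We index the places above $\ell$ by $\tau$, so that the reductions of $A$ at these places are the reductions of the $A^\tau$ at $v_0$.

By (b), none of these reductions is exceptional. To see that they are ordinary, we argue as in \cite{BZ}. If $a=\pi+\overline\pi$, the trace in (b) is $aa'/\ell$, which has absolute value at most $4$. It is therefore not an integer, and $a$ is prime to $\ell$. This proves (1).

Embed $\overline\Q$ in $\overline\Q_\ell$ and in $\overline\Q_t$. For each $\tau$, the group $\Gal_\Q$ permutes the four embeddings of $F(\pi_\tau)$ and preserves their partition into $\{c_1,e_1\}$ and $\{c_2,e_2\}$. Let $g\in\Gal_\Q$ be non-trivial on $F$, so that it exchanges these two pairs. From \eqref{gamma} and \eqref{xi} we find:
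\[\begin{array}{c|cccc}
(gc_1,gc_2)&(c_2,c_1)&(e_2,e_1)&(c_2,e_1)&(e_2,c_1)\\\hline
\val(g\xi_\tau)&r&r&-r&3r
\end{array}\]
The permutation is even in the first two cases and odd in the last two. For $\tau\in J$, the $F$-linear isogeny identifies $F(\pi_\tau)$ with $F(\pi_1)$ together with the labeled embeddings. So $\val(g\xi_\tau)$ is the same for all $\tau\in J$.

By (a), there is $\delta\in\Gal_{\Q_t}$ which acts on the embeddings of $F(\pi_\tau)$ as a transposition if $\tau\in J$, and trivially if $\tau\notin J$. Replacing $g$ by $g\delta$ thus changes the common value of $\val(g\xi_\tau)$ for $\tau\in J$, and leaves the other values unchanged. So $\xi=\prod_\tau\xi_\tau$ has two conjugates with different valuations. It is therefore not a power of $\ell$ times a root of unity, which means that $\log\xi\neq0$.
\end{proof}

\subsection{The antilinear case}
In the remaining case, Theorem \ref{main} follows from Chebotarev's theorem.

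\begin{proposition}\label{conjugate}
Assume that there is an $F$-antilinear isogeny $A^\tau\to A$ for some $\tau$. Then Theorem \ref{main} holds for $x$.
\end{proposition}
\begin{proof}
Suppose that the set $\cK$ of Frobenius fields is finite. Enlarging $K$ and lifting $\tau$, we may assume that $K$ contains them all. Let $n$ be the order of $\tau$, and let $d$ be $12$ times the product of their class numbers. For $k\in\cK$ and a prime $\fP$ of $K$, let $z$ be the twelfth power of a generator of $(\mathrm N_{K/k}\fP)^{d/12}$. Then $\fP\mapsto z/\overline z$ is an algebraic Hecke character, and defines a $t$-adic character of $\Gal_K$. Let $\mathcal X$ consist of these characters and the trivial one.

Let $\fP$ be a prime with Frobenius $\tau$ and large residue characteristic $p$. The reduction of $A^\tau$ is the $p$-Frobenius twist of the reduction of $A$, so the two are $F$-linearly isogenous. They are also $F$-antilinearly isogenous. Hence $a=a'$, and $\fP$ is exceptional. If it is supersingular, then $(\alpha/\overline\alpha)^d=1$. Otherwise it is ordinary by Lemma \ref{ordinary}, and $\alpha$ or $\overline\alpha$ generates $\mathrm N_{K/k}\fP$ for some $k\in\cK$. By Chebotarev's theorem and continuity, every $g\in\Gal_\Q$ above $\tau$ therefore satisfies
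\begin{equation}\label{finiteval}
\frac{\tr(g^{nd}|U_1)^2}{\det(g^{nd}|U_1)}\in\bigl\{2+\phi(g^n)+\phi(g^n)^{-1}:\phi\in\mathcal X\bigr\}.
\end{equation}
Fix $g$, and replace it by $gh$ with $h$ in the closed commutator subgroup of $\Gal_K$. The right hand side does not change.

On the other hand, the antilinear isogeny shows that conjugation by $g$ exchanges the representations $U_1$ and $U_2$. So there is an automorphism $s$ of $U_1\oplus U_2$, exchanging the summands, such that $sfs^{-1}$ acts as $gfg^{-1}$ for $f\in\Gal_K$. By Schur's lemma, $n$ is even and $(gh)^n$ acts on $U_1$ as a scalar multiple of $((sh)^2)^{n/2}$. By \S\ref{galois}, the elements $(sh)^2|U_1$ cover a non-empty open subset of $\mathrm{PGL}_2(\Q_t)$. So the left hand side of \eqref{finiteval} takes infinitely many values, which is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{proof}

The following lemma removes the oscillating terms of Proposition \ref{local}.

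\begin{lemma}\label{mean}
Let $C\in W$, let $(d_i)$ be a sequence in $W$ tending to zero, and let $u_i\in\Z_\ell^\times$. If $C+\sum_id_i(u_i-1)u_i^j$ tends to zero as $j\to\infty$, then $C=0$.
\end{lemma}
\begin{proof}
For a continuous function $f:\Z_\ell^\times\to\Q_\ell$, put
\[\mathcal F(f)=Cf(1)+\sum_id_i(u_i-1)f(u_i).\]
This linear map is continuous for the supremum norm. The functions $y^{j+(\ell-1)\ell^k}$ converge uniformly to $y^j$ as $k\to\infty$, so the hypothesis gives $\mathcal F(y^j)=0$ for all $j\geq0$. Polynomials are dense by Mahler's theorem, so $\mathcal F=0$. Taking for $f$ the characteristic function of $1+\ell^k\Z_\ell$, we get $C\equiv0\pmod{\ell^k}$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Extending $K$ changes the set of Frobenius fields by at most finitely many elements. So we may assume that $A$ is semistable and that $K$ is as in \S\ref{sec_choice}. By Proposition \ref{conjugate}, we may also assume that the hypothesis of Proposition \ref{choice} holds. Let $\ell$ be the prime given there, and choose $r$ as in \S\ref{ST}, the same for all $v\mid\ell$.

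Assume for contradiction that the set $\cK$ of Frobenius fields is finite. Let $\Psi$ be given by Proposition \ref{borcherds}, with $w$ divisible by $\ell-1$. By \eqref{reciprocity} and Proposition \ref{away}, we have $\sum_{v\mid\ell}I_v(n)=0$ for all $n\geq1$. Proposition \ref{local} then shows that
\[\frac w{1-\ell}\sum_{v\mid\ell}\log\xi_v+\sum_{v\mid\ell}\Bigl(P_v^+(\mu_v^{j+1})-P_v^+(\mu_v^j)-P_v^-(\nu_v^{j+1})+P_v^-(\nu_v^j)\Bigr)\]
tends to zero as $j\to\infty$. If $P=\sum d_iy^i\in W\langle y\rangle$, then
\[P(\mu^{j+1})-P(\mu^j)=\sum_id_i(\mu^i-1)(\mu^i)^j.\]
So Lemma \ref{mean} applies, and gives $w\sum_v\log\xi_v=0$. As $w\neq0$, this contradicts Proposition \ref{choice}(2).

The last assertion of the theorem follows from Lemma \ref{ordinary}.
\end{proof}

\section{Applications: K3 surfaces, abelian surfaces and newforms}\label{app}

\subsection{K3 surfaces}
\begin{proof}[Proof of Theorem \ref{k3}]
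Embed $K$ in $\mathbb C$, and let $V$ be the rational transcendental lattice of $X$, with the opposite of the intersection form. It has signature $(2,2)$ and non-square discriminant. Its field of Hodge endomorphisms is not a CM field, so it is totally real \cite{Zar}. The dimension of $V$ over this field is then at least $3$ \cite[Lemma 3.2]{vG}, so the field is $\Q$, and the Hodge group is $\mathrm{SO}(V)$ \cite{Zar}.

After a finite extension of $K$, the Kuga--Satake construction gives a point $x\in M(K)$ and a $\Gal_K$-equivariant isomorphism of $V_t$ with the transcendental part of $H^2(X_{\overline K},\Q_t(1))$, see \cite{Del}, \cite{And} and \cite[\S9.1]{SSTT}. The Mumford--Tate group of $A_x$ is $G$, so $\End(A_{x,\overline K})\otimes\Q=B$.

By Theorem \ref{main}, there are infinitely many places of good reduction of $X$ at which $x$ is exceptional and ordinary. At such a place, a power of Frobenius acts on $H^2(X_{\overline K},\Q_t(1))$ with the eigenvalue $1$ of multiplicity $20$ and with two further eigenvalues $(\alpha/\overline\alpha)^{\pm1}$, of slopes $\pm1$. So the reduction of $X$ is ordinary. It has geometric Picard rank $20$ by the Tate conjecture for ordinary K3 surfaces \cite{Nyg}.
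\end{proof}

\subsection{Abelian surfaces and newforms}
\begin{proof}[Proof of Theorem \ref{surf}]
Let $F=\End(S_{\overline K})\otimes\Q$, and let $V$ be the sum of a hyperbolic plane and the norm form of $F$. Then $B=M_2(F)$ and $M$ is a Hilbert modular surface for $F$. After a finite extension of $K$, the fourfold $S^2$ is isogenous to $A_x$ for some $x\in M(K)$. At an exceptional ordinary place, the characteristic polynomial of Frobenius on $S$ over a finite extension $\bF_q$ of the residue field is $(X^2-aX+q)^2$, with $a\in\Z$ prime to $q$. By Honda--Tate theory, the reduction is isogenous over $\bF_q$ to the square of an ordinary elliptic curve, whose endomorphism algebra is the Frobenius field. We conclude by Theorem \ref{main} and Lemma \ref{ordinary}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{newform}]
The coefficient field $F$ is real, and it is the geometric endomorphism algebra of the abelian surface over $\Q$ attached to the newform \cite{Rib}. Let $p$ be a prime given by Theorem \ref{surf}, with imaginary quadratic field $k$. Since infinitely many $k$ occur, we may assume that the only roots of unity in $Fk$ are $\pm1$. The Frobenius endomorphism $\pi$ at $p$ satisfies $\pi+p/\pi=a_p$, and a power of $\pi$ generates $k$, so $F(\pi)=Fk$. The non-trivial automorphism of $Fk/k$ fixes a power of $\pi$, so it sends $\pi$ to $\pm\pi$. Hence $a_p'=\pm a_p$ and $a_p^2\in\Z$. Finally, $a_p\neq0$ because the reduction is ordinary.
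\end{proof}

\end{document}
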